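\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb F}
\newcommand{\PO}{\mathrm P\Omega}
\newcommand{\PG}{\mathrm P\Gamma}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Five conjugates suffice: a proof of Vdovin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group with no nontrivial solvable normal subgroup. We prove that every solvable subgroup of $G$ has five conjugates with trivial intersection. The number five is best possible. This proves Vdovin's conjecture and the seven-conjugates conjecture of Babai, Goodman and Pyber, and so answers both parts of Problem 17.41 of the Kourovka Notebook. The new step is a treatment of all orthogonal and exceptional groups of Lie type, by a method that transports a base from a section of a group to the whole group without increasing its size.
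\end{abstract}

\maketitle

\section{Introduction}

All groups are finite and act on the right, and $G/H$ denotes the set of right cosets. A \emph{base} is a tuple of points with trivial stabiliser in $G$. For a core-free subgroup $H$, let $b(G,H)$ be the least length of a base in $G/H$. This is the least number of conjugates of $H$ with trivial intersection. Let $\reg(G,H)$ be the number of regular orbits of $G$ on $(G/H)^5$.

Suppose that $G$ has trivial solvable radical and that $H$ is solvable. Problem 17.41 of the Kourovka Notebook \cite{Kou} asks whether (a) $b(G,H)\le7$, a conjecture attributed to Babai, Goodman and Pyber (cf.\ \cite{BGP}), and whether (b) $b(G,H)\le5$, as conjectured by Vdovin. We prove both.

\begin{main}\label{main1}
Let $G\ne1$ be a finite group with trivial solvable radical, and let $H$ be a solvable subgroup of $G$. Then there are $x,y,z,t$ in the socle of $G$ such that
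\[
H\cap H^x\cap H^y\cap H^z\cap H^t=1 .
\]
Moreover, $\reg(G,H)\ge5$.
\end{main}

The bound is sharp, since $b(S_8,S_4\wr S_2)=5$. Passing to the quotient by the radical gives a statement about all finite groups: \emph{the solvable radical is the intersection of five conjugates of any given maximal solvable subgroup.}

\subsection*{Previous results}
Call a nonabelian simple group $T$ \emph{good} if $\reg(TH,H)\ge5$ for every solvable $H\le\Aut(T)$. Vdovin \cite{Vd} reduced his conjecture to the assertion that all nonabelian simple groups are good. Baykalov proved this for alternating groups \cite{BayA}, and later for linear, unitary and symplectic groups \cite{BayT,BayL,BayU}. Burness settled the sporadic groups \cite{Bu23}. He also proved the conjecture when $H$ is a maximal subgroup of $G$ \cite{Bu21}. Very recently Zheng \cite{Zh} found the optimal exponent in the inequality $|G|\le|G:H|^c$ of \cite{BGP}. That inequality gives no upper bound on $b(G,H)$, and both parts of Problem 17.41 are stated as conjectures in \cite{Zh}.

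Two families of simple groups remained. In neither is it enough to replace $H$ by a maximal subgroup containing it. For orthogonal groups, subspace stabilisers have unbounded base size. For exceptional groups, Burness \cite{Bu18} showed that maximal subgroups have base size at most five, apart from certain parabolic subgroups of $E_6(q)$ and $E_7(q)$, which have base size six for every $q$.

\subsection*{What is new}
We settle both families, with arbitrary outer automorphisms.

\begin{main}\label{main2}
Every simple orthogonal group $\PO^\varepsilon_n(q)$ with $n\ge7$, and every simple exceptional group of Lie type, is good.
\end{main}

The method is as follows. Suppose $H\le X<G$. We look for five elements $g_i$ such that the group $D=\bigcap X^{g_i}$, which may be large, \emph{centralises every $g_i$}. Then
\[
\bigcap_i H^{a_ig_i}\le D\cap\bigcap_i H^{a_i}\qquad\text{for all }a_1,\dots,a_5\in X.
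\]
The $g_i$ depend only on the geometry of $G/X$, and the $a_i$ are chosen by induction in the simple sections of $X$. The two choices use the same five conjugates, so the number five does not grow in the induction. The idea was suggested by the treatment of intransitive subgroups in \cite{BayA}, where conjugating elements are modified by transpositions.

We need no description of solvable subgroups, no fixed point ratios and no computer calculations beyond those in the quoted results. These results are stated in Theorems \ref{known}, \ref{primO} and \ref{primE} and in Section \ref{sec:end}. Theorems \ref{main1} and \ref{main2} depend on the classification of finite simple groups.

\section{Frames}

A $5$-tuple $(\delta_1,\dots,\delta_5)$ of points of a $G$-set is \emph{unbalanced} if the pairs $(\delta_i,\delta_j)$ with $i\ne j$ do not all lie in one $G$-orbit. For example, a nonconstant tuple with a repeated entry is unbalanced.

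\begin{lemma}\label{count}
Let $H\le M<G$.
\begin{enumerate}
\item[(i)] $\reg(G,H)\ge|M:H|^5\reg(G,M)$.
\item[(ii)] If $(G/H)^5$ contains an unbalanced base, then $\reg(G,H)\ge5$.
\item[(iii)] If $b(G,M)\le4$, then $\reg(G,H)\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each base in $(G/M)^5$ has $|M:H|^5$ preimages in $(G/H)^5$, and all of them are bases.

(ii) The group $A_5$ permutes the coordinates and commutes with $G$, so it permutes the regular $G$-orbits. If there are at most four of these, it fixes each one. Then every even rearrangement of a base lies in the $G$-orbit of that base. As $A_5$ is $2$-transitive, no base is unbalanced.

(iii) We have $b(G,H)\le 4$, so there is a nonconstant base of length four in $G/H$. Repeat one entry and apply (ii).
\end{proof}

\begin{theorem}[Baykalov, Burness]\label{known}
The simple alternating groups \cite{BayA}, the simple groups $\PSL_n(q)$, $\mathrm{PSU}_n(q)$ and $\mathrm{PSp}_n(q)$ \cite{BayT,BayL,BayU}, and the sporadic groups \cite{Bu23} are good.
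\end{theorem}

For sporadic groups, \cite{Bu23} gives $b(TH,H)\le3$, and Lemma \ref{count}(iii) applies.

If $S$ is good and $K\le\Aut(S)$ is solvable, then $\bigcap_{i=1}^5K^{s_i}=1$ for some $s_i\in S$, because every coset of $K$ in $SK$ meets $S$. This is the form in which we use the inductive hypothesis.

\begin{proposition}\label{frame}
Let $T$ be a nonabelian simple group and let $T\le A\le\Aut(T)$. Let $\delta$ be a point of an $A$-set, with stabiliser $X$. Let $g_1,\dots,g_5\in T$, and let $D=\bigcap_iX^{g_i}$ be the stabiliser of $(\delta g_1,\dots,\delta g_5)$. Assume the following.
\begin{enumerate}
\item[(F1)] $D$ centralises each $g_i$.
\item[(F2)] There are a subgroup $X_0$ with $D\le X_0\le X$, good simple groups $S_1,\dots,S_r$ with $r\ge0$, and a homomorphism $\pi\colon X_0\to\prod_j\Aut(S_j)$ such that
\[
\pi(X_0\cap T)\ge\textstyle\prod_jS_j\quad\text{and}\quad D\cap\ker\pi=1.
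\]
\item[(F3)] The tuple $(\delta g_1,\dots,\delta g_5)$ is unbalanced for $A$.
\end{enumerate}
Then $\reg(TH,H)\ge5$ for every solvable subgroup $H$ of $X$.
\end{proposition}

\begin{proof}
Let $K_j$ be the projection of $\pi(H\cap X_0)$ to $\Aut(S_j)$. It is solvable, so there are $s_{1j},\dots,s_{5j}\in S_j$ with $\bigcap_iK_j^{s_{ij}}=1$. Choose $a_i\in X_0\cap T$ with $\pi(a_i)=(s_{i1},\dots,s_{ir})$.

Let $x\in\bigcap_iH^{a_ig_i}$. Since $H^{a_i}\le X$, we have $x\in D\le X_0$. By (F1), for every $i$,
\[
x=g_ixg_i^{-1}\in H^{a_i}\cap X_0=(H\cap X_0)^{a_i}.
\]
Hence $\pi(x)=1$, and $x=1$ by (F2). So $(Ha_ig_i)_i$ is a base for $TH$. The equivariant map $Hg\mapsto\delta g$ sends it to $(\delta g_i)_i$, so it is unbalanced. Now apply Lemma \ref{count}(ii).
\end{proof}

We call $(g_1,\dots,g_5)$ a \emph{frame for $\delta$} if (F1)--(F3) hold. We take $X_0=X$ unless we say otherwise. If $D=1$, then (F1) and (F2) hold with $r=0$.

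\section{Orthogonal groups}

\subsection{Notation and reduction to subspaces}
Let $V$ be an $n$-dimensional space over $\F_q$, of characteristic $p$, with a quadratic form $Q$ whose polar form $(v,w)=Q(v+w)-Q(v)-Q(w)$ is nondegenerate. (Odd-dimensional orthogonal groups in characteristic $2$ are symplectic groups, which are covered by Theorem \ref{known}.) Fix a generator $\zeta$ of $\F_q^\times$.

Let $\Gamma=\Gamma(V)$ be the group of semisimilarities. These are the semilinear bijections $x$, with associated field automorphism $\sigma$, such that
\[
Q(vx)=\mu\,Q(v)^\sigma\qquad(v\in V)
\]
for some $\mu\in\F_q^\times$. The letters $\sigma$ and $\mu$ will always refer to the element $x$ under discussion. Put $\PG(V)=\Gamma/\F_q^\times$. For $n\ge5$ the group $\Omega(V)$ is the derived group of the isometry group, $\PO(V)$ is simple, and $\PG(V)$ embeds in $\Aut(\PO(V))$. For $n\ge7$ it is the full automorphism group, except that it has index $3$ in $\Aut(\PO_8^+(q))$. See \cite[Chapter 2]{KL}.

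\begin{theorem}[Burness]\label{primO}
Let $G$ be almost simple with socle $T=\PO(V)$, where $n\ge7$, and let $M$ be a core-free maximal subgroup of $G$. Then $b(G,M)\le4$ unless, after conjugation in $\Aut(T)$, one of the following holds.
\begin{enumerate}
\item[(i)] $G\le\PG(V)$, and $M$ fixes one of the following objects:
\begin{enumerate}
\item[(a)] a pair $\{V_1,V_2\}$ of nonzero subspaces with $V=V_1\perp V_2$;
\item[(b)] a nonsingular $1$-space, with $q$ even;
\item[(c)] a pair $\{U,U'\}$ of complementary totally singular subspaces;
\item[(d)] a nonzero totally singular subspace $U$.
\end{enumerate}
\item[(ii)] $T=\PO_8^+(q)$, and $M\cap T$ is a parabolic subgroup of type $P_2$ or $P_{1,3,4}$.
\end{enumerate}
\end{theorem}

This is \cite[Theorem 1.1]{Bu07}, with the excluded ``standard'' actions, on subspaces or pairs of subspaces, written out. Their list is read from \cite[\S\S4.1--4.2]{KL}, and from \cite{Kl} for $\PO_8^+(q)$. The stabiliser of a nondegenerate subspace falls under (a). We have allowed all pairs in (a) and (c), although many are already covered by \cite{Bu07}.

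We prove by induction on $n\ge5$ that $T=\PO(V)$ is good. For $n=5,6$ the group $T$ is $\mathrm{PSp}_4(q)$, $\PSL_4(q)$ or $\mathrm{PSU}_4(q)$, and Theorem \ref{known} applies. So let $n\ge7$, let $H\le\Aut(T)$ be solvable, and let $M$ be a maximal subgroup of $G=TH$ containing $H$. Then $M$ does not contain $T$, so it is core-free. By Lemma \ref{count}(iii), Proposition \ref{frame} and Theorem \ref{primO}, it suffices to construct frames for the objects (a)--(d), with $A=\PG(V)$, and for the parabolic subgroups in (ii), with $A=\Aut(T)$.

For (a)--(d) we work in $\Gamma$ and choose the $g_i$ in $\Omega(V)$. The condition $D\cap\ker\pi=1$ then means that $D\cap\ker\pi$ consists of scalars.

For a singular vector $f$ and $w\in f^\perp$, the \emph{Siegel transformation} $\rho(f,w)$ is the isometry
\[
v\longmapsto v+(v,f)w-(v,w)f-Q(w)(v,f)f .
\]
It lies in $\Omega(V)$, and $\rho(f,w+w')=\rho(f,w)\rho(f,w')$; see \cite[Chapter 11]{Ta}. We let $\Gamma$ act semilinearly on $V\otimes V$ by
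\[
(f\otimes w)x=\mu^{-1}\,fx\otimes wx ,
\]
so that scalars act trivially. Direct calculation gives $\rho(f,w)^x=\rho(\mu^{-1}fx,wx)$ and $\rho(\lambda f,\lambda^{-1}w)=\rho(f,w)$. Therefore
\begin{equation}\label{siegel}
\text{if $x$ fixes $f\otimes w$, then $x$ centralises $\rho(f,w)$.}
\end{equation}

\subsection{Orthogonal decompositions}
Let $\delta=\{V_1,V_2\}$ be as in (a), with $n_j=\dim V_j$ and $n_1\le n_2$. Then $n_2\ge4$. Let $X_0$ be the subgroup fixing both $V_1$ and $V_2$. We take
\[
g_i=\rho(f_i,w_i)\quad(1\le i\le4),\qquad g_5=1,
\]
where the $f_i\in V_2$ are nonzero and singular, the $w_i\in V_1$ are nonzero, and $w_1$ is nonsingular. Further conditions will be imposed below.

\emph{Condition} (F1). For $i\le4$ we have $V_1g_i=\{v-(v,w_i)f_i:v\in V_1\}$ and $V_2g_i=(V_1g_i)^\perp$. Hence
\begin{equation}\label{meets}
V_1\cap V_1g_i=V_1\cap w_i^\perp,\qquad V_2\cap V_2g_i=V_2\cap f_i^\perp,\qquad V_1\cap V_2g_i=V_2\cap V_1g_i=0 .
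\end{equation}
Let $x\in D$. If $x$ interchanged $V_1$ and $V_2$, then by \eqref{meets} it would map $V_1\cap w_1^\perp$ to $V_2\cap f_1^\perp$, and hence $\la w_1\ra$ to $\la f_1\ra$. This is impossible, as $w_1$ is nonsingular. So $x\in X_0$.

Now $V_1g_i$ is the only member of $\delta g_i$ that meets $V_2$ trivially, so $x$ fixes it. Since $x$ maps $v-(v,w_i)f_i$ to $vx-\mu^{-1}(vx,w_ix)f_ix$, it follows that
\begin{equation}\label{tensors}
x\text{ fixes }f_i\otimes w_i\qquad(1\le i\le4).
\end{equation}
By \eqref{siegel}, (F1) holds.

\emph{Condition} (F2). There are three cases.

\emph{Case $n_1\ge5$.} Take $g_1=\dots=g_4$, and let $\pi\colon X_0\to\PG(V_1)\times\PG(V_2)$ be the natural map. The groups $\PO(V_j)$ are good by induction, and $\Omega(V_1)\times\Omega(V_2)\le\Omega(V)$. An element of $D\cap\ker\pi$ is a scalar on each $V_j$. The two scalars agree because it fixes $V_1g_1$.

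\emph{Case $n_1\le4<n_2$.} Choose the $w_i$ to span $V_1$. If $n_1\le2$, take $g_3=g_4$. If $n_1\ge3$, take $w_1,w_2$ independent and $f_1,f_2$ independent. Let $\pi\colon X_0\to\PG(V_2)$ be the natural map; again $\PO(V_2)$ is good. Let $x\in D\cap\ker\pi$. After multiplication by a scalar, $x$ is trivial on $V_2$, so $\sigma=1$ and $\mu=1$. By \eqref{tensors}, $x$ fixes every $w_i$. So $x=1$.

\emph{Case $n_2=4$.} Here $n_1\in\{3,4\}$. Choose a basis $f_1,\dots,f_4$ of $V_2$ consisting of singular vectors, with $(f_1,f_2)=1$. To do so, start with a hyperbolic pair $f_1,f_2$ and add the vectors $z+f_1-Q(z)f_2$, where $z$ runs over a basis of its orthogonal complement in $V_2$.

The complement of a hyperplane spans $V_1$. So we can choose $w_2,w_3,w_4\in V_1\setminus w_1^\perp$ such that $w_1,w_2$ are independent and $w_1,\dots,w_4$ span $V_1$. Scale $w_2$ so that $(w_1,w_2)=\zeta$.

Let $x\in D$. The bilinear form $B(f\otimes w,f'\otimes w')=(f,f')(w,w')$ on $V\otimes V$ satisfies $B(tx,t'x)=B(t,t')^\sigma$. By \eqref{tensors}, $\zeta^\sigma=\zeta$, so $\sigma=1$. Also by \eqref{tensors}, $w_ix=\alpha_iw_i$ and $f_ix=\mu\alpha_i^{-1}f_i$ for some scalars $\alpha_i$. From $Q(w_1)\ne0$ and $(w_1,w_i)\ne0$ for $i\ge2$, we get $\alpha_1^2=\mu=\alpha_1\alpha_i$. So $x$ is the scalar $\alpha_1$, and (F2) holds with $r=0$.

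\emph{Condition} (F3). Since $\delta\ne\delta g_1$, this is clear if $g_3=g_4$. In the other cases $3\le n_1\le4$, and both $w_1,w_2$ and $f_1,f_2$ are independent. Then $\dim(V_1g_1\cap V_1g_2)=n_1-2$, and hence $\dim(V_1g_1\cap V_2g_2)\le2$. So $V_1g_1$ meets no member of $\delta g_2$ of its own dimension in a hyperplane. But by \eqref{meets}, each member of $\delta$ meets a member of $\delta g_1$ of its own dimension in a hyperplane. Thus $(\delta,\delta g_1)$ and $(\delta g_1,\delta g_2)$ lie in different orbits.

\subsection{Nonsingular points in characteristic two}
Let $\delta=\la v\ra$ be as in (b). Choose a nonsingular vector $v'$ with $(v,v')\ne0$, and let $r,r'$ be the reflections in $v,v'$. The plane $Y=\la v,v'\ra$ is nondegenerate. The product $rr'$ is a rotation of $Y$ and is trivial on $Y^\perp$, so its order divides $q\pm1$ and is odd. Hence some $g\in\la rr'\ra\le\Omega(V)$ conjugates $r$ to $r'$, and so maps $\la v\ra$ to $\la v'\ra$.

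Consider $(1,g,g,g,g)$. Condition (F3) is clear. The group $D$ fixes $\la v\ra$ and $\la v'\ra$, so it centralises $r$, $r'$ and $g$. This is (F1).

Let $\pi$ be the projective action of $X$ on the symplectic space $v^\perp/\la v\ra$. The image of $X\cap T$ is $\mathrm{Sp}_{n-2}(q)$ \cite[Proposition 4.1.7]{KL}, which is good. An element $x\in D\cap\ker\pi$ acts on $Y^\perp\cong v^\perp/\la v\ra$ as a scalar $\lambda$. Thus $\sigma=1$ and $\mu=\lambda^2$. The eigenvalues of $x$ on $v$ and $v'$ have square $\mu$, so they equal $\lambda$ because $q$ is even. Hence $x$ is a scalar, and (F2) holds.

\subsection{Opposite subspaces}
Let $U\neq0$ be totally singular of dimension $k$. A totally singular subspace is \emph{opposite} to $U$ if it is a complement to $U^\perp$. Fix such a subspace $U'$, with dual bases $e_1,\dots,e_k$ of $U$ and $f_1,\dots,f_k$ of $U'$. Put
\[
W=(U\oplus U')^\perp,\qquad m=\dim W=n-2k .
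\]
Let $L$ be the subgroup of $\Gamma$ fixing $U$ and $U'$. Let $R$ and $R'$ be the unipotent radicals of the stabilisers of $U$ and $U'$. We use the following standard facts.

The group $R$ is generated by the $\rho(e,w)$ with $e\in U$ and $w\in U^\perp$, and it acts regularly on the subspaces opposite to $U$. For $u\in R$ let $t(u)\in\Hom(W,U)$ be the map $y\mapsto yu-y$. Identify $e\otimes w\in U\otimes W$ with the map $y\mapsto-(y,w)e$. Then
\[
t\colon R\longrightarrow\Hom(W,U)=U\otimes W
\]
is surjective and $L$-equivariant, and $t(\rho(e,w))=e\otimes w$ for $w\in W$. Finally, $L\cap\Omega(V)$ contains a copy of $\SL(U)$ acting trivially on $W$ if $k\ge3$, and a copy of $\Omega(W)$ acting trivially on $U$ if $m\ge5$.

The next lemma holds in every dimension.

\begin{lemma}\label{opp}
\textup{(i)} If $u\in R$, then every $x\in L$ fixing $U'u$ centralises $u$.

\textup{(ii)} Suppose that $m>0$ or that $k$ is even. Then there are $u\in R$ and $s\in R'R$ such that $Us=U'$, the subspaces $U,U',U'u$ are pairwise opposite, and every element of $\Gamma$ fixing each of them centralises $u$ and $s$.
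\end{lemma}

\begin{proof}
(i) We have $u^x\in R$ and $U'u^x=U'u$. By regularity, $u^x=u$.

(ii) Let $u=\rho(e_1,e_2)\rho(e_3,e_4)\cdots$, where for odd $k$ the last factor is $\rho(e_k,w)$ with $w\in W$ nonsingular. The matrix with entries $(f_iu,f_j)$ is block diagonal. Its blocks are $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and, for odd $k$, the block $(-Q(w))$. So $U'u$ is opposite to $U'$ as well as to $U$. Hence $U'u=Uu'$ for some $u'\in R'$. Put $s=u'u^{-1}$. By (i), and by (i) with $U$ and $U'$ interchanged, an element fixing the three subspaces centralises $u$ and $u'$.
\end{proof}

\begin{lemma}\label{small}
Let $(k,m)$ be $(2,3)$, $(2,4)$ or $(3,2)$. Then there are $u_1,u_2,u_3\in R$ such that only the scalars in $L$ centralise all three. Moreover, we may take $u_3=\rho(e,a)$ with $0\ne e\in U$ and $a\in W$ nonsingular.
\end{lemma}

\begin{proof}
Choose independent $a,b\in W$ with $Q(a)\ne0$ and $(a,b)\ne0$. If $k=2$, choose $c,d$ so that $a,b,c,d$ span $W$. Put
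\[
t_1=e_1\otimes a+e_2\otimes b,\qquad
t_2=\begin{cases}e_1\otimes c+e_2\otimes d&\text{if }k=2,\\ e_3\otimes a&\text{if }k=3,\end{cases}\qquad
t_3=\zeta e_1\otimes a .
\]
Choose $u_j\in R$ with $t(u_j)=t_j$, taking $u_3=\rho(\zeta e_1,a)$.

Suppose that $x\in L$ centralises each $u_j$. Then it fixes each $t_j$, and so maps $t_1-\lambda t_3$ to $t_1-\lambda^\sigma t_3$. The tensor $t_1-\lambda t_3$ has rank one exactly when $\lambda=\zeta^{-1}$. Hence $\sigma=1$.

Now $x$ fixes $e_1\otimes a$ and $e_2\otimes b$. So $ax=\alpha a$ and $bx=\beta b$, where $\alpha^2=\mu=\alpha\beta$. After multiplication by a scalar, $x$ fixes $a$ and $b$, and $\mu=1$. Then $x$ fixes $e_1$ and $e_2$. Since it fixes $t_2$, it is trivial on $U\oplus W$. By duality it is trivial on $U'$.
\end{proof}

For $e\in U$ and $w\in W$, the map $\rho(e,w)$ is trivial on $U'\cap e^\perp$. Hence
\begin{equation}\label{nonopp}
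U'\cap U'\rho(e,w)\ne0\qquad\text{if }k\ge2 .
\end{equation}

\subsection{Pairs of totally singular subspaces}
Let $\delta=\{U,U'\}$ be as in (c), so $k\ge4$. Put $g=\rho(e_1,e_2)$ and consider $(1,g,g,g,g)$. We have $\delta g=\{U,U'g\}\ne\delta$, so (F3) holds. The group $D$ fixes the common member $U$ of $\delta$ and $\delta g$, and hence fixes $U'$ and $U'g$. So (F1) follows from Lemma \ref{opp}(i).

Take $X_0=L$, and let $\pi$ be its projective action on $U$. The group $\PSL(U)$ is good. An element of $D\cap\ker\pi$ is a scalar on $U$, and hence also a scalar on $U'$. The two scalars agree because it fixes $U'g$, which contains $f_1+e_2$ and meets $U$ trivially. So (F2) holds.

\subsection{Totally singular subspaces}
Let $\delta=U$ be as in (d).

\emph{Case 1: $(k,m)=(2,3)$ or $(2,4)$.} Take $s$ from Lemma \ref{opp} and $u_1,u_2,u_3$ from Lemma \ref{small}. The tuple $(1,s,su_1,su_2,su_3)$ gives the subspaces $U,U',U'u_1,U'u_2,U'u_3$. By Lemmas \ref{opp}(i) and \ref{small}, $D$ consists of scalars. Condition (F3) holds because $U\cap U'=0$, while $U'\cap U'u_3\ne0$ by \eqref{nonopp}.

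\smallskip
\emph{Case 2: $m>0$ or $k$ is even, and Case 1 does not apply.} Since $n\ge7$, we have $k\ge3$ or $m\ge5$. Take $u,s$ from Lemma \ref{opp}(ii). Choose $u_1\in R$ such that $t(u_1)$ has rank $\min(k,m)$. If $(k,m)=(3,4)$, choose $u_2=\rho(e_1,w)$ with $w\in W$ such that $t(u_2)$ is nonzero on the $1$-space $\ker t(u_1)$. Otherwise let $u_2=1$. Consider
\[
(1,\ s,\ su,\ su_1,\ su_2),
\]
which gives the subspaces $U,U',U'u,U'u_1,U'u_2$. By Lemma \ref{opp}, $D$ centralises $s,u,u_1,u_2$. This is (F1). Condition (F3) holds because $U\cap U'=0$ and $U'\cap U'u_2\ne0$.

Let $\pi$ record the projective action of $X$ on $U$ if $k\ge3$, together with its projective action on $U^\perp/U\cong W$ if $m\ge5$. The corresponding simple groups $\PSL(U)$ and $\PO(W)$ are good, by Theorem \ref{known} and by induction. Let $x\in D\cap\ker\pi$. Then $x$ is linear and commutes with the maps $t(u_1),t(u_2)\colon W\to U$. We claim that $x$ acts as a single scalar $\lambda$ on $U\oplus W$.
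\begin{itemize}
\item If $k\ge3$ and $m\ge5$, then $x$ is a scalar on $U$ and on $W$, and $t(u_1)\ne0$.
\item If $k\le2$, then $x$ is a scalar on $W$, and $t(u_1)$ is surjective.
\item If $m\le4$, then $x$ is a scalar on $U$, and $\ker t(u_1)\cap\ker t(u_2)=0$.
\end{itemize}
In each case the claim follows. As $x$ commutes with $s$, it also acts as $\lambda$ on $U'=Us$. So (F2) holds.

\smallskip
\emph{Case 3: $m=0$ and $k$ is odd.} Here $k\ge5$. No subspace in the $\Omega(V)$-orbit of $U$ is opposite to $U$, so we need a different configuration.

Let $v_1,\dots,v_4$ be the standard basis of $\F_q^4$ and put $v_5=-(v_1+\dots+v_4)$. Give $V_1=\bigwedge^2\F_q^4$ the Pfaffian quadratic form. This form has plus type, and each $v_i\wedge\F_q^4$ is a totally singular $3$-space. By Witt's theorem we may write
\[
V=V_1\perp V_2,\qquad U=(v_1\wedge\F_q^4)\oplus Y,
\]
where $\dim V_2=2(k-3)$ and $Y\le V_2$ is totally singular of even dimension $k-3\ge2$.

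Apply Lemma \ref{opp}(ii) to $Y\le V_2$, obtaining $u$ and $s$. Put $(s_1,\dots,s_5)=(1,s,su,1,s)$. Choose $h_i\in\SL_4(p)$ with $v_1h_i=v_i$ and $h_1=1$. Let $g_i$ act as $\bigwedge^2h_i$ on $V_1$ and as $s_i$ on $V_2$. Then $g_i\in\Omega(V)$, because $\SL_4(p)$ is perfect and $s_i$ is a product of Siegel transformations. Put
\[
U_i=Ug_i=(v_i\wedge\F_q^4)\oplus Ys_i .
\]
For $i\ne j$ we have $U_i\cap U_j=\la v_i\wedge v_j\ra$, unless $\{i,j\}$ is $\{1,4\}$ or $\{2,5\}$, when the intersection has dimension $k-2>1$. This gives (F3).

For fixed $i$, the four vectors $v_i\wedge v_j$ with $j\ne i$ satisfy exactly one linear relation up to scalars, namely
\begin{equation}\label{rel}
\sum_{j\ne i}v_i\wedge v_j=0 .
\end{equation}
By \eqref{rel}, the eight $1$-dimensional intersections $U_i\cap U_j$ span $V_1$. So any $x\in D$ fixes $V_1$ and $V_2=V_1^\perp$. It therefore fixes each $v_i\wedge\F_q^4$ and each $Ys_i$. By Lemma \ref{opp}(ii), its restriction to $V_2$ commutes with each $s_i$.

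On $V_1$, the element $x$ fixes all ten $1$-spaces $\la v_i\wedge v_j\ra$. Write $(v_i\wedge v_j)x=\lambda_{ij}\,v_i\wedge v_j$. By \eqref{rel}, $\lambda_{ij}$ does not depend on $j$. Since $\lambda_{ij}=\lambda_{ji}$, all the $\lambda_{ij}$ are equal. So on $V_1$ the map $x$ applies $\sigma$ to the standard coordinates and then multiplies by a scalar. It commutes with $\bigwedge^2h_i$, whose matrix has entries in $\F_p$. This proves (F1).

Let $\pi$ be the projective action on $U$; the group $\PSL(U)$ is good. An element of $D\cap\ker\pi$ acts on $U$ as a scalar. By (F1) it acts as the same scalar on every $Ug_i$. These subspaces span $V$, so (F2) holds.

\subsection{Triality}
It remains to treat Theorem \ref{primO}(ii). Let $T=\PO_8^+(q)$ and $A=\Aut(T)$. We identify a $p$-element of $T$ with the unique $p$-element of $\Omega(V)$ above it.

\begin{lemma}\label{trial}
Let $\rho=\rho(e,a)$ with $e\ne0$ singular and $a\in e^\perp$ nonsingular. Then $C_A(\rho)\le\PG(V)$.
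\end{lemma}

\begin{proof}
By Witt's theorem, $V$ has a basis of mutually orthogonal hyperbolic pairs $y_i,z_i$ $(1\le i\le4)$ with $e=y_3$ and $a=y_4+Q(a)z_4$. The root groups of the three end nodes of the Dynkin diagram are
\[
\{\rho(y_1,\lambda z_2)\},\qquad\{\rho(y_3,\lambda y_4)\},\qquad\{\rho(y_3,\lambda z_4)\}\qquad(\lambda\in\F_q).
\]
A graph automorphism $\tau$ of order three permutes them cyclically, and $A=\la\tau\ra\PG(V)$.

Now $\rho$ is a product of nontrivial elements of the last two groups, and $[V,\rho]=\la e,a\ra$ has dimension $2$. Each of $\rho^{\tau}$ and $\rho^{\tau^2}$ is a product of nontrivial elements of the first group and of one other. Its commutator space therefore has dimension $4$. Conjugation by $\PG(V)$ preserves this dimension, so no element of $\tau^{\pm1}\PG(V)$ centralises $\rho$.
\end{proof}

A parabolic subgroup $P$ of type $P_2$ is the stabiliser in $T$ of a totally singular $2$-space $U$. One of type $P_{1,3,4}$ is the stabiliser of a flag $\la e_1\ra<U$, where $U$ is a totally singular $3$-space. Thus $(k,m)=(2,4)$ or $(3,2)$. Let $P^-$ be the stabiliser of $U'$, or of $\la f_1\ra<U'$, respectively. Then $P^-$ is opposite to $P$ and is $T$-conjugate to $P$.

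Take $u_1,u_2,u_3\in R\le O_p(P)$ from Lemma \ref{small}. Let $A$ act on subgroups by conjugation, take $\delta=P$, and consider the five $T$-conjugates
\[
P,\quad P^-,\quad (P^-)^{u_1},\quad (P^-)^{u_2},\quad (P^-)^{u_3}.
\]
Suppose that $x\in A$ normalises all five. Since $P^-$ is self-normalising in $T$, we have $u_j^xu_j^{-1}\in O_p(P)\cap P^-=1$. So $x$ centralises each $u_j$. By Lemma \ref{trial} applied to $u_3$, we have $x\in\PG(V)$. It then fixes $U$ and $U'$, and $x=1$ by Lemma \ref{small}. Thus $D=1$.

Finally, $P$ and $P^-$ are opposite, whereas $P^-$ and $(P^-)^{u_3}$ are not, by \eqref{nonopp}. Automorphisms preserve opposition, so (F3) holds.

This completes the induction. All simple orthogonal groups $\PO(V)$ with $n\geq 5$ are good.

\section{Exceptional groups}

Let $T$ be a simple exceptional group of Lie type, not isomorphic to a classical group. We include the Tits group, and we use Bourbaki's numbering of simple roots.

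\begin{theorem}[Burness--Liebeck--Shalev, Burness]\label{primE}
Let $G$ be almost simple with socle $T$, and let $M$ be a core-free maximal subgroup of $G$.
\begin{enumerate}
\item[(i)] We have $b(G,M)\le5$, unless $T=E_6(q)$ and $M$ is a parabolic subgroup of type $P_1$ or $P_6$, or $T=E_7(q)$ and $M$ is a parabolic subgroup of type $P_7$.
\item[(ii)] If $M$ is solvable, then $b(G,M)\le4$.
\end{enumerate}
\end{theorem}

Part (i) combines the bound $b(G,M)\le6$ of \cite{BLS} with \cite[Theorem 1]{Bu18}. Part (ii) is contained in \cite[Theorem 2]{Bu21}.

Let $H\le\Aut(T)$ be solvable, and let $M\ge H$ be a maximal subgroup of $G=TH$. If $H=M$, then $\reg(G,H)\ge5$ by Theorem \ref{primE}(ii) and Lemma \ref{count}(iii). If $H<M$ and $b(G,M)\le5$, then $\reg(G,H)\ge2^5$ by Lemma \ref{count}(i). So it suffices to construct frames for the parabolic subgroups in Theorem \ref{primE}(i).

\subsection{The group $E_6(q)$}
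Let $A$ be the subgroup of $\Aut(T)$ generated by the inner, diagonal and field automorphisms. It contains $G$, since $G$ preserves the class of $P_1$ or $P_6$.

We recall the $27$-dimensional module; see \cite{As} and \cite[\S4.10]{Wi}. Let $\mathbb O$ be the split octonion algebra over $\F_q$, with norm $N$, trace $\Tr$ and conjugation $\bar y=\Tr(y)-y$. The polar form $(y,z)=\Tr(y\bar z)$ of $N$ is nondegenerate. Let $J$ be the space of matrices
\[
(a_1,a_2,a_3\mid y_1,y_2,y_3)=
\begin{pmatrix}a_1&y_3&\bar y_2\\ \bar y_3&a_2&y_1\\ y_2&\bar y_1&a_3\end{pmatrix},
\qquad a_i\in\F_q,\ y_i\in\mathbb O,
\]
with the cubic form
\[
\det=a_1a_2a_3-\sum_ia_iN(y_i)+\Tr(y_1y_2y_3),
\]
regarded as a polynomial. The linear maps preserving $\det$ form the simply connected group of type $E_6$ over $\F_q$. The group $A$ is the group of semisimilarities of $\det$, modulo scalars.

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the diagonal matrix units. The stabiliser in $T$ of $\delta=\la\epsilon_1\ra$ is a parabolic subgroup with Levi factor of type $D_5$. After applying a graph automorphism if necessary, we may assume that $M$ fixes $\delta$.

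The partial derivative of $\det$ with respect to $a_i$ is a quadratic form $Q_i$ on $J$. A semisimilarity of $\det$ fixing $\la\epsilon_i\ra$ is a semisimilarity of $Q_i$, so it fixes the radical $J_i$ of the polar form of $Q_i$. For example,
\[
Q_1=a_2a_3-N(y_1),\qquad J_1=\{a_2=a_3=0,\ y_1=0\}.
\]
The quotient $J/J_1$ is the natural $10$-dimensional orthogonal module for the Levi factor. So we obtain $\pi\colon X\to\PG(J/J_1)$ with $\pi(X\cap T)\ge\PO_{10}^+(q)$. This group is good by the previous section.

The group $\SL_3(p)$ acts on $J$ by $Y\mapsto h^{\mathsf T}Yh$, and preserves $\det$. Let $g_1=g_5=1$. Let $g_2,g_3,g_4\in T$ be induced by matrices $h\in\SL_3(p)$ with first rows $(0,1,0)$, $(0,0,1)$ and $(1,1,1)$. The points $\delta g_i$ are
\[
\la\epsilon_1\ra,\quad\la\epsilon_2\ra,\quad\la\epsilon_3\ra,\quad\la\epsilon\ra,\quad\la\epsilon_1\ra,
\qquad\text{where }\epsilon=(1,1,1\mid1,1,1).
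\]
So (F3) holds.

Represent an element of $D$ by a $\sigma$-semilinear map $x$, scaled so that $\epsilon x=\epsilon$. It fixes each $\la\epsilon_i\ra$. It also fixes the three octonion coordinate spaces, since these are the intersections $J_i\cap J_j$. Hence it fixes each of the six components of $\epsilon$, and it has the form
\[
(a_1,a_2,a_3\mid y_1,y_2,y_3)\longmapsto(a_1^\sigma,a_2^\sigma,a_3^\sigma\mid\theta_1(y_1),\theta_2(y_2),\theta_3(y_3)),
\]
where the $\theta_i$ are $\sigma$-semilinear bijections of $\mathbb O$ fixing $1$. Comparing terms in $\det$ shows that the multiplier of $x$ is $1$, and that
\[
N(\theta_i(y))=N(y)^\sigma,\qquad\Tr\bigl(\theta_1(y_1)\theta_2(y_2)\theta_3(y_3)\bigr)=\Tr(y_1y_2y_3)^\sigma .
\]
By the first identity and $\theta_1(1)=1$, the map $\theta=\theta_1$ commutes with conjugation and satisfies $\Tr(\theta(y)\theta(z))=\Tr(yz)^\sigma$. Putting $y_3=1$ in the second identity and using nondegeneracy gives $\theta_2=\theta$. Putting $y_2=1$ gives $\theta_3=\theta$.

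Thus $x$ applies the additive map $\theta$ to each of the nine entries of a matrix. The entries of $h^{\mathsf T}Yh$ are $\F_p$-linear combinations of the entries of $Y$. So $x$ commutes with $\SL_3(p)$, and (F1) holds.

Suppose also that $\pi(x)=1$. Then $x$ is a scalar on $J/J_1$, and the scalar is $1$ because $x$ fixes $\epsilon_2$. So $\theta=1$, and $x=1$. This is (F2). Therefore $E_6(q)$ is good.

\subsection{The group $E_7(q)$}
Let $A=\Aut(T)$ act on subgroups by conjugation, and let $\delta=P$ be the standard parabolic subgroup of $T$ of type $P_7$. Let $P^-$ be the standard opposite parabolic subgroup. Put $R=O_p(P)$, $R^-=O_p(P^-)$ and $L=P\cap P^-$. The derived group $K$ of $L$ is quasisimple, and $S=K/Z(K)$ is the good simple group $E_6(q)$. The group $X=N_A(P)$ acts on $P/R\cong L$. This gives $\pi\colon X\to\Aut(S)$ with $\pi(P)\ge S$.

The group $R$ is abelian, and is the product of the $27$ root groups whose roots have $\alpha_7$-coefficient $1$. It has no proper nontrivial $K$-invariant subgroup. Indeed, a nontrivial $K$-invariant subgroup is normal in the standard Sylow $p$-subgroup of $T$. It therefore meets the centre of that group, which is the highest root group. The nontrivial elements of the $27$ root groups are all $K$-conjugate, so the subgroup is $R$. The same holds for $R^-$.

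Consider the roots with the following coefficients on $\alpha_1,\dots,\alpha_7$:
\[
\beta_1=(2,2,3,4,3,2,1),\qquad\beta_2=(0,1,1,2,2,2,1),\qquad\beta_3=(0,0,0,0,0,0,1).
\]
They are mutually orthogonal, so their root $\SL_2$-subgroups commute. Their sum is $2\omega_7$, where $\omega_7$ is the fundamental weight. In Chevalley notation, put
\[
u=\prod_{i=1}^3x_{\beta_i}(1)\in R,\qquad v=\prod_{i=1}^3x_{-\beta_i}(-1)\in R^-,\qquad s=uvu .
\]
Then $s$ represents the product of the reflections in the $\beta_i$. This product maps $\omega_7$ to $\omega_7-\sum_i\beta_i=-\omega_7$. Hence $P^s=P^-$, and so $P^v=(P^-)^{u^{-1}}$.

Consider $(1,s,v,1,1)$. Condition (F3) is clear. The group $D$ normalises $P$, $P^-$ and $P^v$. Now $v$ is the unique element of $R^-$ that conjugates $P$ to $P^v$, and $u^{-1}$ is the unique element of $R$ that conjugates $P^-$ to $P^v$. So $D$ centralises $v$, $u$ and $s$. This is (F1).

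Let $x\in D\cap\ker\pi$. It normalises $K$ and acts trivially on $K/Z(K)$. As $K$ is perfect, $x$ centralises $K$. So $C_R(x)$ is $K$-invariant. It contains $u\ne1$, and hence equals $R$. In the same way $x$ centralises $R^-$. Since $T=\la R,R^-\ra$, we get $x=1$. This is (F2).

Therefore $E_7(q)$ is good, and Theorem \ref{main2} is proved.

\section{Proof of Theorem \ref{main1}}\label{sec:end}

By Theorems \ref{main2} and \ref{known} and the classification, every nonabelian finite simple group is good. The remaining step is Vdovin's reduction \cite{Vd}; we include a proof in the form we need.

We use a theorem of Seress \cite[Theorem 1.2]{Se}: a solvable permutation group $P$ of degree $r\ge1$ has a regular orbit on the colourings $c\colon\{1,\dots,r\}\to\{1,\dots,5\}$. There are in fact at least five such orbits. Otherwise $A_5$, permuting the colours, would fix one of them. It would act on that orbit through the centraliser of the regular group $P$. This centraliser is isomorphic to $P$ and so is solvable. Then $A_5$ would fix a colouring, which is absurd.

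Let $G$ and $H$ be as in Theorem \ref{main1}. The socle $N$ of $G$ is a direct product of nonabelian simple groups, and $C_G(N)=1$. Put $G_1=NH$. Write $N=N_1\times\dots\times N_l$, where each $N_i$ is the product of one $H$-orbit of simple factors.

Fix $i$, and let $T$ be one of the $r$ simple factors of $N_i$. Let $K\le\Aut(T)$ be the group induced by $N_H(T)$, and let $P\le S_r$ be the group induced by $H$ on the factors. Both are solvable. Identify the other factors with $T$ through conjugation by elements of $H$. The action on $N_i$ then gives a homomorphism
\[
G_1\longrightarrow(TK)\wr P
\]
with kernel $C_{G_1}(N_i)$. It maps $H$ into $K\wr P$ and $N_i$ onto $T^r$.

Let $\Delta=TK/K$, and let the wreath product act on $\Delta_i=\Delta^r$ in product action. Then $H$ fixes a point of $\Delta_i$, the group $N_i$ is transitive on $\Delta_i$, and the other $N_j$ act trivially.

Since $T$ is good, there are $\gamma_1,\dots,\gamma_5\in\Delta^5$ in distinct regular $TK$-orbits. To a colouring $c$ attach
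\[
\gamma_c=(\gamma_{c(1)},\dots,\gamma_{c(r)})\in(\Delta^5)^r=\Delta_i^5 .
\]
If an element of $(TK)\wr P$ maps $\gamma_c$ to $\gamma_{c'}$, then its image in $P$ maps $c$ to $c'$. Also, only the identity of $(TK)^r$ fixes $\gamma_c$. So five regular $P$-orbits of colourings give five regular orbits of $(TK)\wr P$ on $\Delta_i^5$.

The group $G_1$ is transitive on $\Delta_1\times\dots\times\Delta_l$, and $H$ fixes a point of this set. Since $\bigcap_iC_{G_1}(N_i)=1$, the group $G_1$ has at least five regular orbits on $5$-tuples of its points. By Lemma \ref{count}(i), $\reg(G_1,H)\ge5$.

Finally, $G_1/H=\{Hn:n\in N\}$ is a subset of $G/H$. An element of $G$ that maps one point of this subset into the subset lies in $G_1$. So bases for $G_1$ in $(G_1/H)^5$ are bases for $G$, and bases in distinct $G_1$-orbits lie in distinct $G$-orbits. Hence $\reg(G,H)\ge5$, and $\bigcap_{j=1}^5H^{n_j}=1$ for some $n_1,\dots,n_5\in N$. Conjugating by $n_1^{-1}$ completes the proof. \qed

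\begin{thebibliography}{99}

\bibitem{As} M. Aschbacher, \emph{The 27-dimensional module for $E_6$. I}, Invent. Math. 89 (1987), 159--195.

\bibitem{BGP} L. Babai, A. J. Goodman and L. Pyber, \emph{Groups without faithful transitive permutation representations of small degree}, J. Algebra 195 (1997), 1--29.

\bibitem{BayA} A. A. Baykalov (Baikalov), \emph{Intersection of conjugate solvable subgroups in symmetric groups}, Algebra and Logic 56 (2017), 87--97.

\bibitem{BayT} A. A. Baykalov, \emph{Intersection of conjugate solvable subgroups in finite classical groups}, PhD thesis, University of Auckland, 2021; summary in Bull. Aust. Math. Soc. (2022).

\bibitem{BayL} A. A. Baykalov, \emph{Base sizes for finite linear groups with solvable stabilisers}, J. Group Theory (2025); arXiv:2408.08510.

\bibitem{BayU} A. A. Baykalov, \emph{Base sizes for finite unitary and symplectic groups with solvable stabilisers}, Internat. J. Algebra Comput. (2025).

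\bibitem{Bu07} T. C. Burness, \emph{On base sizes for actions of finite classical groups}, J. London Math. Soc. 75 (2007), 545--562.

\bibitem{Bu18} T. C. Burness, \emph{On base sizes for almost simple primitive groups}, J. Algebra 516 (2018), 38--74.

\bibitem{Bu21} T. C. Burness, \emph{Base sizes for primitive groups with soluble stabilisers}, Algebra Number Theory 15 (2021), 1755--1807.

\bibitem{Bu23} T. C. Burness, \emph{On soluble subgroups of sporadic groups}, Israel J. Math. 254 (2023), 313--340.

\bibitem{BLS} T. C. Burness, M. W. Liebeck and A. Shalev, \emph{Base sizes for simple groups and a conjecture of Cameron}, Proc. London Math. Soc. 98 (2009), 116--162.

\bibitem{Kou} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{Kl} P. B. Kleidman, \emph{The maximal subgroups of the finite 8-dimensional orthogonal groups $P\Omega_8^+(q)$ and of their automorphism groups}, J. Algebra 110 (1987), 173--242.

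\bibitem{KL} P. B. Kleidman and M. W. Liebeck, \emph{The subgroup structure of the finite classical groups}, London Math. Soc. Lecture Note Series 129, Cambridge University Press, 1990.

\bibitem{Se} \'A. Seress, \emph{The minimal base size of primitive solvable permutation groups}, J. London Math. Soc. 53 (1996), 243--255.

\bibitem{Ta} D. E. Taylor, \emph{The geometry of the classical groups}, Heldermann, Berlin, 1992.

\bibitem{Vd} E. P. Vdovin, \emph{On the base size of a transitive group with solvable point stabilizer}, J. Algebra Appl. 11 (2012), 1250015.

\bibitem{Wi} R. A. Wilson, \emph{The finite simple groups}, Graduate Texts in Mathematics 251, Springer, 2009.

\bibitem{Zh} S. Zheng, \emph{The optimal exponent in the Babai--Goodman--Pyber theorem}, arXiv:2611.32149 (2026).

\end{thebibliography}

\end{document}
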